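\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\GG}{\mathbb G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\ddc}{\mathrm{dd}^{\mathrm c}}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}

\title{K-polystability and twisted K\"ahler--Einstein metrics in big classes}
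\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a big cohomology class contains a K\"ahler--Einstein metric twisted by a given positive klt current if and only if the data is K-polystable in the valuative sense. No uniformity is assumed, and continuous automorphisms are allowed. It is enough to test quasi-monomial valuations, and prime divisors suffice when the twist has analytic singularities. For general twists they do not suffice, already on $\mathbb P^2$. The existence direction needs no positivity of the twist, and holds on all compact K\"ahler manifolds and klt pairs. The main tool is a concentration theorem for almost minimizers of the Ding functional.
\end{abstract}

\noindent\textbf{\textit{Keywords:}} K\"ahler--Einstein metric, K-polystability, big class, valuation.

\section{Introduction}

The Yau--Tian--Donaldson (YTD) problem asks for an algebraic condition that is necessary and sufficient for the existence of a canonical metric. For K\"ahler--Einstein (KE) metrics on Fano manifolds the answer is K-polystability \cite{Ber16,CDS15,Tia15}, and the same is now known for log Fano pairs \cite{Li22,XZ20,LXZ22}. For twisted KE metrics in big classes, the known existence theorems require uniform stability. Here we remove this requirement and obtain an exact criterion.

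Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $n$, and let $\theta$ be a smooth closed real $(1,1)$-form whose class is big. Choose a smooth form $\eta$ and a smooth function $f$ with $\Ric\omega=\theta+\eta+\ddc f$, where $\ddc=i\partial\bar\partial/2\pi$. The twist is a current $\eta_\psi=\eta+\ddc\psi$, with $\psi$ quasi-plurisubharmonic (qpsh) and $e^{-\psi}\in L^1$. Put $\theta_u=\theta+\ddc u$ and $\mu=e^{f-\psi}\omega^n$. The twisted KE equation $\Ric\theta_u=\theta_u+\eta_\psi$ amounts to
\begin{equation}\label{eq:KE}
\theta_u^n=e^{-u}\mu,\qquad u\in\PSH(X,\theta)\text{ with minimal singularities}.
\end{equation}
All products of currents are non-pluripolar \cite{BEGZ10}.

For a prime divisor $E\subset Y\xrightarrow{\pi}X$ over $X$, let $A_X(E)$ be its log discrepancy and $\nu(\psi,E)$ the generic Lelong number of $\psi\circ\pi$ along $E$. Darvas and Zhang \cite{DZ24} considered
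\[
A_\psi(E)=A_X(E)-\nu(\psi,E),\qquad
S_\theta(E)=\frac1{\vol\{\theta\}}\int_0^\infty\vol(\{\pi^*\theta\}-t\{E\})\,dt,
\]
and the invariant $\delta_\psi=\inf_E A_\psi(E)/S_\theta(E)$. For $\eta_\psi\ge0$ they proved that \eqref{eq:KE} is solvable if $\delta_\psi>1$, and only if $\delta_\psi\geq1$. Earlier results for ample classes are in \cite{BBJ21,Zha24}; see also \cite{RS21} for certain semipositive twisting forms. There have been two recent advances. In \cite{DZ26}, Darvas and Zhang showed that $\delta_\psi>1$ gives a solution for any twist, also on klt pairs. For $\eta_\psi\ge0$, Li--Sun--Wang--Zhou \cite{LSWZ26} proved a Bando--Mabuchi theorem, and deduced that $\delta_\psi>1$ is equivalent to \emph{unique} solvability.

These results leave open the case $\delta_\psi=1$. For positive twists it contains all data with more than one solution, as well as data with none. The extension to continuous automorphism groups was proposed in the introduction of \cite{DZ24}.

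Both $A_\psi$ and $S_\theta$ extend to the space $\Val_X$ of valuations of finite log discrepancy (\S\ref{sec:val}, \S\ref{sec:S}). We call a real holomorphic vector field $\xi\ne0$ a \emph{product field} if it has a zero, its flow is relatively compact in $\Aut(X)$, and the flows of both $\xi$ and $i\xi$ preserve $\eta_\psi$. The flow of $i\xi$ contracts almost all of $X$ to a submanifold $F_\xi$, and the rates of contraction define a monomial valuation $v_\xi$ (\S\ref{sec:prod}). We call $v_\xi$ a \emph{product valuation}.

\begin{definition}\label{def:poly}
The triple $(X,\{\theta\},\eta_\psi)$ is K-polystable if for all $v\in\Val_X$
\begin{equation}\label{eq:poly}
A_\psi(v)\ge S_\theta(v),\quad\text{with equality only if $v$ is a product valuation.}
\end{equation}
\end{definition}

Our main result is the following YTD correspondence.

\begin{theorem}\label{thm:main}
Suppose that $\eta_\psi\ge0$. The following are equivalent.
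\begin{itemize}
\item[(i)] Equation \eqref{eq:KE} has a solution.
\item[(ii)] $(X,\{\theta\},\eta_\psi)$ is K-polystable.
\item[(iii)] Condition \eqref{eq:poly} holds for all quasi-monomial valuations.
\end{itemize}
If $\psi$ has analytic singularities, for instance if it is bounded, they are also equivalent to:
\begin{itemize}
\item[(iv)] Condition \eqref{eq:poly} holds for $\ord_E$, for all prime divisors $E$ over $X$.
\end{itemize}
\end{theorem}

For general $\psi$, condition (iv) is too weak. We construct a positive twist on $\mathbb P^2$ such that $A_\psi(E)>S_\theta(E)$ for every $E$, while \eqref{eq:KE} has no solution (Proposition \ref{prop:example}). Positivity is also needed for (i)$\Rightarrow$(ii). On an elliptic curve with a flat form $\theta$ of volume $d>2$ and twist $-\theta$, a constant solves \eqref{eq:KE}, although $\delta_\psi=2/d<1$. For existence, however, positivity plays no role:

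\begin{theorem}\label{thm:exist}
Let the twist $\eta_\psi$ be arbitrary. If $(X,\{\theta\},\eta_\psi)$ is K-polystable, then \eqref{eq:KE} has a solution.
\end{theorem}

The same holds on klt pairs (Theorem \ref{thm:klt}). Since $\delta_\psi>1$ implies K-polystability (Corollary \ref{cor:Phi}), this contains the existence theorems of \cite{DZ24,DZ26}.

The proof rests on a description of how the Ding functional fails to be proper. With $I_\theta$ the Monge--Amp\`ere energy, put for $u\in\cE^1(X,\theta)$
\[
\cD(u)=-\log\int_Xe^{-u}d\mu-I_\theta(u),\qquad J_\theta(u)=\sup_Xu-I_\theta(u),\qquad
\nu_u=\frac{e^{-u}\mu}{\int_Xe^{-u}d\mu}.
\]
We call $\nu_u$ the Gibbs measure of $u$, and write $Z(v)\subset X$ for the center of a valuation $v$.

\begin{theorem}\label{thm:conc}
Suppose that $\delta_\psi\ge1$. Then $\cD$ is finite on $\cE^1(X,\theta)$. Let $\varphi_j\in\cE^1(X,\theta)$ with $J_\theta(\varphi_j)\to\infty$.
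\begin{itemize}
\item[(a)] $\liminf_j\cD(\varphi_j)/J_\theta(\varphi_j)\ge0$.
\item[(b)] If $\cD(\varphi_j)/J_\theta(\varphi_j)\to0$, then there is $v\in\Val_X$ with $A_\psi(v)=S_\theta(v)$ such that, along a subsequence, $\nu_{\varphi_j}(K)\to0$ for every compact $K\subset X\setminus Z(v)$. Every automorphism preserving $\theta$ and all $\varphi_j$ preserves $Z(v)$.
\end{itemize}
\end{theorem}

Part (a) is contained in \cite{DZ26}. The point of (b) is that the mass goes to the center of a \emph{single} valuation. Under K-polystability this center is some $F_\xi$, and we exclude concentration there by moving the Gibbs measures to a balanced position. We also obtain a transcendental version of a theorem of Blum--Jonsson \cite{BJ20}:

\begin{corollary}\label{cor:min}
For any big class and any twist there is $v\in\Val_X$ with $A_\psi(v)=\delta_\psi S_\theta(v)$.
\end{corollary}

Several ideas are borrowed. Applying Demailly--Koll\'ar continuity to Legendre transforms of geodesic segments is the idea behind \cite{DZ26}. The inequality in Proposition \ref{prop:key} is a form of \cite[Proposition 4.5]{DZ24}; what we add is its equality case. Balancing goes back to Aubin's work on the sphere \cite{Aub79}. The implication (i)$\Rightarrow$(ii) follows the strategy of Berman \cite{Ber16}, and depends on the preprint \cite{LSWZ26}. The passage to divisors adapts \cite{BLX22,LXZ22}, and depends on the preprint \cite{Che25}. The proof of Theorem \ref{thm:exist} uses neither preprint, nor convexity of any functional.

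\paragraph{Future directions.} On singular pairs we prove only the existence direction. On non-projective manifolds we do not know whether the valuation in Corollary \ref{cor:min} is quasi-monomial.

\paragraph{Organization.} Section \ref{sec:pre} collects background material. Theorem \ref{thm:conc} and Corollary \ref{cor:min} are proved in Section \ref{sec:conc}. Section \ref{sec:KE} contains the proofs of Theorem \ref{thm:exist} and of its converse for positive twists. In Section \ref{sec:bir} we complete the proof of Theorem \ref{thm:main} and give the example on $\mathbb P^2$.

\section{Preliminaries}\label{sec:pre}

\subsection{Finite energy pluripotential theory}

We use the notation of \cite{DZ24}. Thus $u\preceq u'$ means $u\le u'+C$ for some constant $C$, and $V_\theta$ is the largest nonpositive $\theta$-psh function. The largest $\theta$-psh function below $\min(u,u')$ is $P(u,u')$, and $P[u]$ is the a.e.\ increasing limit of $P(u+C,V_\theta)$ as $C\to\infty$. We call $u$ \emph{strictly} $\theta$-psh if $\theta_u\ge\varepsilon\omega$ for some $\varepsilon>0$. Put
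\[
\mass(u)=\frac1{\vol\{\theta\}}\int_X\theta_u^n\in[0,1],\qquad \mass(-\infty)=0 .
\]
We need the following facts.
\begin{itemize}
\item[(P1)] If $u\preceq u'$, then $\mass(u)\le\mass(u')$ \cite{WN19}. If these masses are equal and positive, then $P[u]=P[u']$ \cite[Theorem 1.3]{DDL18a}.
\item[(P2)] If $P=P(u,u')\not\equiv-\infty$, then $\theta_P^n\le\mathbf 1_{\{P=u\}}\theta_u^n+\mathbf 1_{\{P=u'\}}\theta_{u'}^n$ \cite[Lemma 3.7]{DDL18a}.
\item[(P3)] If $u\le0$, then $\mathbf 1_{\{u=0\}}\theta_u^n=\mathbf 1_{\{u=0\}}\theta^n$. Moreover $\theta_{V_\theta}^n=\mathbf 1_{\{V_\theta=0\}}\theta^n$ \cite{DT21}. So the probability measure $\rho=\theta_{V_\theta}^n/\vol\{\theta\}$ has bounded density, and $\rho(\{u=0\})\le\mass(u)$ for $u\le0$.
\item[(P4)] The energy $I_\theta$ is increasing and upper semicontinuous in the $L^1$ topology, $I_\theta(V_\theta)=0$, and $I_\theta(u+C)=I_\theta(u)+C$. On $\cE^1(X,\theta)$ we have $I_\theta(u)-I_\theta(u')\ge\frac1{\vol\{\theta\}}\int_X(u-u')\theta_u^n$. The sets $\{\sup_Xu=0,\ J_\theta(u)\le C\}$ are $L^1$-compact \cite{BEGZ10,DDL18b}.
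\end{itemize}

Let $\cI(\varphi)$ be the ideal sheaf of germs $h$ with $|h|^2e^{-\varphi}$ locally integrable.

\begin{theorem}[\cite{DK01,GZ15,Hie14}]\label{thm:DK}
Let $\varphi_j\to\varphi$ in $L^1$, where $\varphi_j,\varphi\in\PSH(X,C\omega)$. If $e^{-\varphi}$ is integrable near a compact set $K$, then so is $e^{-p\varphi}$ for some $p>1$, and $e^{-\varphi_j}\to e^{-\varphi}$ in $L^1(K)$. If $\varphi_j\nearrow\varphi$ a.e., then $\cI(\varphi_j)=\cI(\varphi)$ for large $j$.
\end{theorem}

\subsection{Valuations and integrability}\label{sec:val}

For a nonzero coherent ideal $\fa$, we write $\log|\fa|^2$ for a qpsh function that is locally $\log\sum|f_k|^2+O(1)$, with $f_k$ generators of $\fa$. A qpsh function has \emph{analytic singularities} if it equals a finite sum $\sum c_k\log|\fa_k|^2$, $c_k>0$, up to a bounded function.

For a divisorial valuation $w=c\ord_E$ put $A_X(w)=cA_X(E)$ and $w(\varphi)=c\,\nu(\varphi,E)$, normalized by $w(\log|\fa|^2)=w(\fa)$. We regard $w$ as a point of the compact space of all maps from nonzero coherent ideals to $[0,\infty]$, with pointwise convergence. For $v$ in this space let
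\[
A_X(v)=\liminf_{w\to v,\ w\text{ divisorial}}A_X(w),\qquad \Val_X=\{v\ne0: A_X(v)<\infty\}.
\]
Elements of $\Val_X$ take finite values, since $w(\fa)\le A_X(w)/\mathrm{lct}(\fa)$. For projective $X$ they are the nontrivial real valuations of $\mathbb C(X)$ of finite log discrepancy, and $A_X$ is the usual function \cite{JM12}; see \cite{MP24} for the K\"ahler setting. The center $Z(v)$ is the common zero set of the ideals $\fa$ with $v(\fa)>0$.

For qpsh $\varphi$ and divisorial $v$, Demailly's estimates give (\cite{BFJ08}, \cite[Appendix B]{BBJ21})
\begin{equation}\label{eq:Dem}
v(\cI(m\varphi))\le m\,v(\varphi)\le v(\cI(m\varphi))+A_X(v),\qquad m\ge1.
\end{equation}
Hence, along any net of divisorial valuations $w\to v$ with $A_X(w)$ bounded, $w(\varphi)$ converges to $v(\varphi):=\lim_m v(\cI(m\varphi))/m$. This defines $v(\varphi)$ and $A_\psi(v)=A_X(v)-v(\psi)$ on $\Val_X$, and \eqref{eq:Dem} persists. We record four properties.
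\begin{itemize}
\item[(V1)] $v$ is additive and positively homogeneous on qpsh functions, $v(\max(\varphi,\varphi'))=\min(v(\varphi),v(\varphi'))$, and $\varphi\preceq\varphi'$ implies $v(\varphi)\ge v(\varphi')$.
\item[(V2)] If $\theta$-psh functions $u_j$ increase to $u$ a.e., then $v(u_j)\to v(u)$. In particular $v(P[u])=v(u)$.
\item[(V3)] If $u\preceq u'$ have the same positive mass, then $v(u)=v(u')$.
\item[(V4)] If $e^{-\varphi}\in L^1$, then $v(\varphi)\le A_X(v)$.
\end{itemize}
Here (V1) is inherited from divisorial valuations, (V2) follows from \eqref{eq:Dem} and Theorem \ref{thm:DK}, (V3) from (P1) and (V2), and (V4) from \eqref{eq:Dem} with $m=1$.

The next lemma is in the spirit of \cite{BFJ08,JM12}. Except in \S\ref{sec:klt}, we use it with $\chi=0$.

\begin{lemma}\label{lem:val}
Let $\varphi,\chi$ be qpsh, with $\chi$ having analytic singularities. If $e^{\chi-\varphi}$ is not integrable near $x$, there is $v\in\Val_X$ with $x\in Z(v)$ and $A_X(v)+v(\chi)\le v(\varphi)$.
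\end{lemma}

\begin{proof}
For $m\geq2$ let $\varphi_m=\frac1m\log|\cI(m\varphi)|^2$ and $p=m/(m-1)$. By definition $e^{\varphi_m-\varphi}\in L^m$. By H\"older's inequality, $e^{p(\chi-\varphi_m)}$ is not integrable near $x$. On a log resolution of $\chi$ and $\varphi_m$ we thus find a prime divisor $E_m$, whose image contains $x$, with
\[
A_X(E_m)\le p\big(\nu(\varphi_m,E_m)-\nu(\chi,E_m)\big)\le p\big(\nu(\varphi,E_m)-\nu(\chi,E_m)\big).
\]
Let $v$ be a cluster point of $\ord_{E_m}/A_X(E_m)$. Then $A_X(v)\le1\le v(\varphi)-v(\chi)$, so $v\in\Val_X$. If $\fa$ does not vanish at $x$, then $\ord_{E_m}(\fa)=0$ for all $m$, so $v(\fa)=0$. Hence $x\in Z(v)$.
\end{proof}

\subsection{Product valuations}\label{sec:prod}

Let $\GG$ be the identity component of the closed subgroup of $\Aut(X)$ preserving $\eta_\psi$. Let $\xi$ be a product field, and $T_\xi\subset\GG$ the closure of its flow. We recall some classical facts \cite{Fra59,Ati82}.

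For a $T_\xi$-invariant K\"ahler metric, a field in the Lie algebra of $T_\xi$ is Hamiltonian exactly when it has a zero. So $i\xi=\nabla h_\xi$, and we normalize $h_\xi$ to have mean zero. The function $h_\xi$ is Morse--Bott, and $F_\xi=\{h_\xi=\max h_\xi\}$ is a connected complex submanifold. The flow $g_t=\exp(t\,i\xi)$ takes every point outside a pluripolar set to $F_\xi$ as $t\to\infty$; this pluripolar set is the union of the other stable manifolds. In particular $F_\xi$ does not depend on the metric.

Near a point of $F_\xi$ there are coordinates with $g_t(z)=(e^{-a_1t/2}z_1,\dots,e^{-a_nt/2}z_n)$, $a_k\ge0$. We let $v_\xi$ be the monomial valuation with weights $a_k$. That is, $v_\xi(\fa)$ is the least value of $\sum a_k\alpha_k$ over the monomials $z^\alpha$ that occur in elements of $\fa$. Its center is $F_\xi$. For a small polydisc $B$ in this chart, with normalized Lebesgue measure $\lambda_B$,
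\begin{equation}\label{eq:wt}
\int_B\log|\fa|^2\circ g_t\,d\lambda_B=-t\,v_\xi(\fa)+O(1),\qquad t\to\infty.
\end{equation}
Indeed, if $f_k$ are generators of $\fa$, the functions $e^{tv_\xi(\fa)/2}f_k\circ g_t$ converge uniformly on $B$, and not all limits are zero.

For $g\in\GG$ define $\rho_g$ by $g^*\mu=e^{-\rho_g}\mu$. Since $\Ric\mu=\theta+\eta_\psi$, we have $\ddc\rho_g=g^*\theta-\theta$, so $\rho_g$ is smooth. Then $u^g:=u\circ g+\rho_g$ defines an action of $\GG$ on $\PSH(X,\theta)$, with
\begin{equation}\label{eq:action}
\theta_{u^g}=g^*\theta_u,\qquad e^{-u^g}\mu=g^*(e^{-u}\mu),\qquad I_\theta(u^g)=I_\theta(u)+c(g).
\end{equation}
The constant $c(g)$ is independent of $u\in\cE^1(X,\theta)$, by the cocycle formula for the energy. Hence $c:\GG\to\RR$ is a homomorphism.

\section{Delta invariant and concentration}\label{sec:conc}

\subsection{Expected Lelong numbers}\label{sec:S}

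For $v\in\Val_X$ put $\sigma(v)=v(V_\theta)$ and $\tau(v)=\sup\{v(u):u\in\PSH(X,\theta)\}$. Skoda's uniform integrability and (V4) give $\tau(v)<\infty$. Define
\[
\phi^v_t=\sup\{u\in\PSH(X,\theta):u\le0,\ v(u)\ge t\},\qquad S_\theta(v)=\int_0^\infty\mass(\phi^v_t)\,dt.
\]
For $t<\tau(v)$, Choquet's lemma, (V1) and (V2) show that $\phi^v_t$ is $\theta$-psh, $v(\phi_t^v)\ge t$, $\sup_X\phi_t^v=0$ and $P[\phi^v_t]=\phi^v_t$. The same holds at $t=\tau(v)$ by a decreasing limit. The curve $t\mapsto\phi^v_t$ is concave, decreasing and left continuous. It equals $V_\theta$ for $t\le\sigma(v)$ and $-\infty$ for $t>\tau(v)$. Note that
\begin{equation}\label{eq:char}
v(u)\ge t\iff u\preceq\phi^v_t .
\end{equation}
For $v=\ord_E$ we recover $S_\theta(E)$, by the proof of \cite[Lemma 4.4]{DZ24}.

\begin{lemma}\label{lem:S}
We have $\sigma(v)<S_\theta(v)<\tau(v)$. For $\sigma(v)<t<\tau(v)$ we have $0<\mass(\phi^v_t)<1$, and there is a strictly $\theta$-psh function $u$ with $v(u)=t$.
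\end{lemma}

\begin{proof}
Take a strictly $\theta$-psh $u_0$, and $\fa$ with $v(\fa)>0$. Then $u_0+\varepsilon\log|\fa|^2$ is $\theta$-psh for small $\varepsilon>0$, so $\tau(v)>\sigma(v)$. Given $t$, choose $u_1\in\PSH(X,\theta)$ with $v(u_1)>t$. Some convex combination $u$ of $V_\theta,u_1,u_0$, with small positive weight on $u_0$, has $v(u)=t$. It is strictly $\theta$-psh, so $\mass(\phi^v_t)\ge\mass(u)>0$. As $v(\phi^v_t)>v(V_\theta)$, (V3) gives $\mass(\phi_t^v)<1$. Integrating in $t$ gives the first assertion.
\end{proof}

A \emph{normalized curve} is a concave increasing map $(0,\infty)\ni s\mapsto\phi_s\in\PSH(X,\theta)$ with
\begin{equation}\label{eq:norm}
\int_0^\infty\big(1-\mass(\phi_s)\big)\,ds\le1.
\end{equation}

\begin{proposition}\label{prop:key}
Let $\{\phi_s\}_s$ be a normalized curve and $v\in\Val_X$. Then $v(\phi_1)\le S_\theta(v)$, and $v(\phi_s)<S_\theta(v)$ for $s>1$. Up to scaling, at most one $v\in\Val_X$ satisfies $v(\phi_1)=S_\theta(v)$.
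\end{proposition}

\begin{proof}
Suppose that $v(\phi_{s_0})\ge S_\theta(v)$ for some $s_0\ge1$. The function $s\mapsto v(\phi_s)$ is convex and decreasing. So it lies above a line $\ell(s)=v(\phi_{s_0})-b(s-s_0)$ with $b\ge0$, and $\mass(\phi_s)\le\mass(\phi^v_{\ell(s)})$. If $b=0$, then $\mass(\phi_s)\le\mass(\phi^v_{S_\theta(v)})<1$ for all $s$, contradicting \eqref{eq:norm}. So $b>0$, and
\[
1\ge\int_0^\infty\big(1-\mass(\phi^v_{\ell(s)})\big)ds
=\frac1b\int_0^{\ell(0)}\big(1-\mass(\phi^v_t)\big)dt
\ge\frac{\ell(0)-S_\theta(v)}b=s_0+\frac{v(\phi_{s_0})-S_\theta(v)}b.
\]
Hence $s_0=1$ and $v(\phi_1)=S_\theta(v)$, which proves both inequalities. All the estimates used are then equalities, so
\begin{equation}\label{eq:equal}
\mass(\phi_s)=\mass(\phi^v_{\ell(s)})\quad\text{for a.e. }s>0.
\end{equation}

Let $v'$ also satisfy $v'(\phi_1)=S_\theta(v')$, with line $\ell'$ of slope $-b'<0$. By Lemma \ref{lem:S}, for $s$ in an open interval $U\ni1$ the masses of $\phi^v_{\ell(s)}$ and $\phi^{v'}_{\ell'(s)}$ are positive. By \eqref{eq:char}, \eqref{eq:equal} and (V3), for a.e.\ $s\in U$ we get $v'(\phi^v_{\ell(s)})=v'(\phi_s)\ge\ell'(s)$. The same holds with $v$ and $v'$ exchanged. So, for a.e.\ $s\in U$ and all $u\in\PSH(X,\theta)$,
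\[
v(u)\ge\ell(s)\iff v'(u)\ge\ell'(s).
\]
Approximating $s$ from both sides, we see that $v(u)=\ell(s)$ implies $v'(u)=\ell'(s)$, for every $s\in U$.

By Lemma \ref{lem:S} there is a strictly $\theta$-psh $u$ with $v(u)=\ell(1)$. Given $\fa$, apply the last statement to $u$ and to $u+\varepsilon\log|\fa|^2$, with $\varepsilon$ small. We obtain $v(\fa)/b=v'(\fa)/b'$.
\end{proof}

\begin{corollary}\label{cor:Phi}
For $v\in\Val_X$ put $\Phi_v=\phi^v_{S_\theta(v)}$. Then $w(\Phi_v)\le S_\theta(w)$ for all $w\in\Val_X$, with equality exactly when $w$ is a multiple of $v$. Moreover $A_\psi(v)\ge\delta_\psi S_\theta(v)$.
\end{corollary}

\begin{proof}
With $b=\tau(v)-S_\theta(v)$, the curve $\phi_s=\phi^v_{\tau(v)-bs}$ is normalized, $\phi_1=\Phi_v$, and $v(\Phi_v)\ge S_\theta(v)$. Proposition \ref{prop:key} gives the first claim. For divisorial $w$ we get $\delta_\psi w(\Phi_v)\le\delta_\psi S_\theta(w)\le A_\psi(w)$. Now let $w\to v$ with $A_X(w)\to A_X(v)$.
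\end{proof}

\subsection{The proof of Theorem \ref{thm:conc}}

By Corollary \ref{cor:Phi}, $A_\psi\ge S_\theta$ on $\Val_X$. If $u\in\cE^1(X,\theta)$, then $v(u)=\sigma(v)<S_\theta(v)\le A_\psi(v)$ for all $v$, by (V3) and Lemma \ref{lem:S}. So $e^{-u}\in L^1(\mu)$ by Lemma \ref{lem:val}. By Theorem \ref{thm:DK} and (P4),
\begin{equation}\label{eq:lsc}
\cD\text{ is finite, $L^1$-lower semicontinuous, and bounded below on each set }\{J_\theta\le C\}.
\end{equation}

\emph{Step 1: a limit curve.} Normalize $\sup_X\varphi_j=0$, and put $d_j=J_\theta(\varphi_j)=-I_\theta(\varphi_j)$. For $s\ge0$ let
\[
\phi_{j,s}=P(V_\theta,\varphi_j+sd_j).
\]
This is concave and increasing in $s$, and $\varphi_j=\phi_{j,0}\le\phi_{j,s}\le V_\theta$. The functions $s\mapsto\int_X\phi_{j,s}\omega^n$ are concave and uniformly bounded. So the maps $s\mapsto\phi_{j,s}\in L^1$ are equi-Lipschitz on compact subsets of $(0,\infty)$. After passing to a subsequence, $\phi_{j,s}\to\phi_s$ in $L^1$ for all $s>0$, where $\phi_s\leq0$ is $\theta$-psh, concave and increasing in $s$.

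We claim that $\{\phi_s\}_s$ is normalized. Let $m_j(s)=\rho(\{\phi_{j,s}=0\})$. By (P2) and (P3), the probability measure $\theta^n_{\phi_{j,s}}/\vol\{\theta\}$ gives mass at least $1-m_j(s)$ to $\{\phi_{j,s}=\varphi_j+sd_j\}$. On this set $\phi_{j,s}-\phi_{j,s-h}\ge hd_j$ for $0<h\le s$. By (P4),
\[
I_\theta(\phi_{j,s})-I_\theta(\phi_{j,s-h})\ge hd_j\big(1-m_j(s)\big).
\]
Sum over $s=h,\dots,Nh$. The left-hand sides add up to at most $d_j$, so $h\sum_{k=1}^N(1-m_j(kh))\le1$.

For $q>0$ we have $m_j(s)\le\int e^{q\phi_{j,s}}d\rho\to\int e^{q\phi_s}d\rho$, since $\rho$ has bounded density. Letting $q\to\infty$ and using (P3), we get $\limsup_jm_j(s)\le\rho(\{\phi_s=0\})\le\mass(\phi_s)$. Hence $h\sum_{k\ge1}(1-\mass(\phi_{kh}))\le1$. Since $\mass(\phi_s)$ is monotone, letting $h\to0$ proves \eqref{eq:norm}.

\emph{Step 2: integral bounds.} If $e^{-\phi_s}$ is $\mu$-integrable near a compact set $K$, then Theorem \ref{thm:DK} gives, for large $j$,
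\begin{equation}\label{eq:bound}
\int_Ke^{-\varphi_j}d\mu\le e^{sd_j}\int_Ke^{-\phi_{j,s}}d\mu\le Ce^{sd_j}.
\end{equation}
For $s>1$, Proposition \ref{prop:key} gives $v(\phi_s)<A_\psi(v)$ for all $v$. By Lemma \ref{lem:val}, \eqref{eq:bound} then holds with $K=X$, so $\cD(\varphi_j)\ge(1-s)d_j-\log C$. The argument applies to every subsequence of the original sequence, and (a) follows.

\emph{Step 3: concentration.} Under the hypothesis of (b), $\int_Xe^{-\varphi_j}d\mu=e^{(1+o(1))d_j}$. Let $\Sigma$ be the closed set of points near which $e^{-\phi_1}$ is not $\mu$-integrable, and let $K\subset X\setminus\Sigma$ be compact. By concavity, $\phi_{1-\varepsilon/2}\ge\phi_1+\varepsilon\phi_{1/2}$. By openness (Theorem \ref{thm:DK}) and H\"older's inequality, $e^{-\phi_s}$ is therefore $\mu$-integrable near $K$ for some $s<1$. Now \eqref{eq:bound} gives $\nu_{\varphi_j}(K)\to0$. In particular $\Sigma\ne\emptyset$.

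For $x\in\Sigma$, Lemma \ref{lem:val} and Proposition \ref{prop:key} provide $v_x$ with $x\in Z(v_x)$ and
\[
S_\theta(v_x)\le A_\psi(v_x)\le v_x(\phi_1)\le S_\theta(v_x).
\]
By the uniqueness in Proposition \ref{prop:key}, all $v_x$ are multiples of one valuation $v$. Thus $A_\psi(v)=S_\theta(v)$ and $\Sigma\subset Z(v)$.

Finally, an automorphism $g$ preserving $\theta$ and all $\varphi_j$ preserves $\phi_1$. Then $(g_*v)(\phi_1)=S_\theta(g_*v)$, so $g_*v$ is a multiple of $v$, and $g(Z(v))=Z(v)$.\qed

\begin{proof}[Proof of Corollary \ref{cor:min}]
We have $\delta_\psi>0$ by \cite[\S4]{DZ24}. As $S_{c\theta}=cS_\theta$, we may rescale $\theta$, adjusting $\eta$, so that $\delta_\psi=1$. Suppose that no valuation has $A_\psi=S_\theta$. Then Theorem \ref{thm:conc} and \eqref{eq:lsc} give $\cD\ge\varepsilon J_\theta-C$ for some $\varepsilon,C>0$. By \cite[Proposition 5.4]{DZ24}, this implies $\delta_\psi>1$, a contradiction.
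\end{proof}

\section{Twisted K\"ahler--Einstein metrics}\label{sec:KE}

\subsection{The proof of Theorem \ref{thm:exist}}

We prove a stronger statement, which only involves the centers of valuations.

\begin{proposition}\label{prop:exist}
Suppose that $\delta_\psi\ge1$, and that for every $v\in\Val_X$ with $A_\psi(v)=S_\theta(v)$ there is a product field $\xi$ with $Z(v)=F_\xi$. Then \eqref{eq:KE} has a solution.
\end{proposition}

\begin{proof}
Let $T$ be a maximal compact torus of $\GG$. Average $\omega,\theta,\eta$ over $T$, and change $\psi$ by a smooth function so that $\eta_\psi$ stays the same. For $g\in T$ the function $\rho_g$ is then constant, and it vanishes because $g^*\mu$ and $\mu$ have the same mass. So $\mu$ is $T$-invariant. The product fields in the Lie algebra of $T$, together with $0$, form a vector space $\fs$, and $\xi\mapsto h_\xi$ is linear on $\fs$.

\emph{Step 1: $\cD$ is $\GG$-invariant.} By \eqref{eq:action}, $\cD(u^g)=\cD(u)-c(g)$. If $c\neq0$, choose $g$ with $c(g)>0$, and let $\varphi_k=(V_\theta)^{g^k}$. Then $\cD(\varphi_k)=\cD(V_\theta)-kc(g)$, so $J_\theta(\varphi_k)\to\infty$ by \eqref{eq:lsc}. Also $J_\theta(\varphi_k)\le k\sup_X\rho_g-kc(g)$. This contradicts Theorem \ref{thm:conc}(a).

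\emph{Step 2: balancing.} Call $u\in\cE^1(X,\theta)$ \emph{balanced} if it is $T$-invariant and $\int_Xh_\xi\,d\nu_u=0$ for all $\xi\in\fs$. We claim that every $T$-invariant $u$ has a balanced translate. Define a continuous map $M:\fs\to\fs^*$ by
\[
\langle M(\zeta),\xi\rangle=\int_Xh_\xi\circ\exp(i\zeta)\,d\nu_u .
\]
Since $\nu_u$ is absolutely continuous, for $\xi\ne0$ the function $r\mapsto\langle M(r\xi),\xi\rangle$ increases to $\max h_\xi>0$. By compactness of the unit sphere of $\fs$, we have $\langle M(\zeta),\zeta\rangle>0$ on a large sphere. By Brouwer's theorem $M(\zeta)=0$ for some $\zeta$. The automorphism $g=\exp(-i\zeta)$ commutes with $T$, and $\nu_{u^g}=\exp(i\zeta)_*\nu_u$. So $u^g$ is balanced.

\emph{Step 3: $\cD\ge\varepsilon J_\theta-C$ on balanced potentials, for some $\varepsilon,C>0$.} Otherwise there are balanced $\varphi_j$ with $\cD(\varphi_j)\le J_\theta(\varphi_j)/j-j$. By \eqref{eq:lsc}, $J_\theta(\varphi_j)\to\infty$. By Theorem \ref{thm:conc}, a subsequence of $\nu_{\varphi_j}$ concentrates on a $T$-invariant set $Z(v)$, where $A_\psi(v)=S_\theta(v)$. By assumption $Z(v)=F_\xi$ for a product field $\xi$.

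Let $H$ be the identity component of the stabilizer of $F_\xi$ in $\GG$. It contains $T$ and $T_\xi$, and $T$ is a maximal compact torus of $H$. In a connected Lie group, maximal compact tori are conjugate. So $gT_\xi g^{-1}\subset T$ for some $g\in H$. Then $\xi'=g_*\xi\in\fs$ and $F_{\xi'}=g(F_\xi)=Z(v)$. Along the subsequence,
\[
0=\int_Xh_{\xi'}\,d\nu_{\varphi_j}\longrightarrow\max h_{\xi'}>0,
\]
which is absurd.

\emph{Step 4: the solution.} By Steps 1 and 2, $\cD$ restricted to $T$-invariant potentials has a minimizing sequence of balanced potentials with supremum $0$. By Step 3, (P4) and \eqref{eq:lsc}, a subsequence converges to a $T$-invariant minimizer $u$.

Let $h$ be continuous and $T$-invariant, and let $P(u+th)$ be the largest $\theta$-psh function below $u+th$. It is $T$-invariant, so
\[
t\mapsto-\log\int_Xe^{-u-th}d\mu-I_\theta(P(u+th))
\]
has a minimum at $t=0$. Differentiating with \cite[Lemma 4.2]{BBGZ13} gives $\int h\,d\nu_u=\int h\,\theta_u^n/\vol\{\theta\}$. Both measures are $T$-invariant, so they are equal. After adding a constant, $\theta_u^n=e^{-u}\mu$. The density is in $L^p$ for some $p>1$, so $u$ has minimal singularities \cite[Theorem B]{BEGZ10}.
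\end{proof}

\subsection{The case of klt pairs}\label{sec:klt}

We take the setting of \cite{DZ26}. Let $(W,\Delta)$ be a compact normal K\"ahler klt pair with $\Delta\ge0$ and adapted measure $\mu_W$. Let $\theta_W$ be a smooth form in a big class, and $\psi_W$ a qpsh function with $e^{-\psi_W}\in L^1(\mu_W)$. Let $\pi:X\to W$ be a functorial log resolution, and put $\theta=\pi^*\theta_W$. The measure $e^{-\psi_W}\mu_W$ lifts to $\mu=e^{\chi-\psi}\omega^n$, where $\psi,\chi$ are qpsh and $\chi$ has analytic singularities. We define K-polystability as in Definition \ref{def:poly}, with $\Ric\mu-\theta$ in place of $\eta_\psi$ and $A_X(v)+v(\chi)-v(\psi)$ in place of $A_\psi(v)$.

\begin{theorem}\label{thm:klt}
If this data is K-polystable, then $\theta_u^n=e^{-u}\mu$ has a solution with minimal singularities.
\end{theorem}

\begin{proof}
Section \ref{sec:S} and Lemma \ref{lem:val} apply on $X$ as stated. The rest of the argument needs two changes.

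First, $\theta$-psh functions descend to $W$. By \cite[Theorem 1.1]{DZ26}, the openness and continuity assertions of Theorem \ref{thm:DK} hold on $W$ for the measure $\mu_W$. We use them for compact sets of the form $\pi^{-1}(K)$. The proof of Theorem \ref{thm:conc} then goes through, with concentration on $\pi^{-1}(\pi(Z(v)))$ in place of $Z(v)$.

Second, in Proposition \ref{prop:exist} we take the Hamiltonians $h_\xi$ with respect to the $T$-average $\beta$ of $\pi^*\omega_W$, where $\omega_W$ is K\"ahler. They exist, as differences of Hamiltonians for $\beta+\omega$ and $\omega$. The form $\beta$ is semipositive and cohomologous to $\pi^*\omega_W$. So it is positive on some open set and vanishes along the fibers of $\pi$. Consequently $h_\xi$ is nonconstant, nondecreasing along the flow of $i\xi$, and constant on $F_\xi$ and on the connected fibers of $\pi$. Thus $h_\xi=\max h_\xi>0$ on $\pi^{-1}(\pi(F_\xi))$. This is what Steps 2 and 3 require.
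\end{proof}

\subsection{The converse}

We return to smooth $X$, and assume $\eta_\psi\ge0$ from now on. Then $-K_X$ is big, so $X$ is projective. If $\delta_\psi\ge1$, then $e^{-V_\theta-\psi}\in L^1$. Mixing $V_\theta$ with a small multiple of a strictly $\theta$-psh function, we find a K\"ahler current in $c_1(X)$ with trivial multiplier ideal. Nadel vanishing gives
\begin{equation}\label{eq:Nadel}
H^1(X,\mathcal O_X)=H^2(X,\mathcal O_X)=0.
\end{equation}
We use the following part of the Bando--Mabuchi theorem of Li--Sun--Wang--Zhou.

\begin{theorem}[{\cite[Theorem B]{LSWZ26}}]\label{thm:BM}
Let $\{u_t\}_{t\in[0,k]}$ be the weak geodesic joining two solutions of \eqref{eq:KE}. There is a real holomorphic vector field $\xi$ such that the flows of $\xi$ and $i\xi$ preserve $\eta_\psi$, the flow of $\xi$ preserves $\theta_{u_0}$, and $\exp(t\,i\xi)^*\theta_{u_t}=\theta_{u_0}$ for $t\in[0,k]$.
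\end{theorem}

\begin{proposition}\label{prop:converse}
If $\eta_\psi\geq0$ and \eqref{eq:KE} has a solution, then $(X,\{\theta\},\eta_\psi)$ is K-polystable.
\end{proposition}

\begin{proof}
Let $u_0$ be a solution. By \cite[Propositions 5.7 and 5.8]{DZ24}, $u_0$ minimizes $\cD$ and $\delta_\psi\ge1$. So $A_\psi\ge S_\theta$ by Corollary \ref{cor:Phi}. Suppose that $A_\psi(v)=S_\theta(v)=:S$.

\emph{Step 1: a ray of solutions.} The curve $\{\phi^v_\tau\}_\tau$ is a bounded maximal test curve in the sense of \cite[\S3]{DZ24}. By \cite[Theorems 3.7 and 3.9]{DZ24}, $r_t=\sup_\tau(\phi^v_\tau+t\tau)$ is a geodesic ray with
\[
V_\theta\le r_t\le V_\theta+t\tau(v),\qquad \phi^v_\tau=\inf_{t>0}(r_t-t\tau),\qquad I_\theta(r_t)=tS.
\]
The slope formula \cite[Theorem 1.4]{DZ24} and (V4) give
\[
\liminf_{t\to\infty}\frac{\cD(r_t)}t=-S+\sup\Big\{\tau:\int_Xe^{-\phi^v_\tau}d\mu<\infty\Big\}\le-S+A_\psi(v)=0.
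\]
Choose $C$ with $|u_0-V_\theta|\le C$. By the comparison principle, the geodesics on $[0,k]$ from $u_0$ to $r_k-kS+C$ decrease with $k$, and stay within $C$ of $r_t-tS$. They also satisfy a uniform bound $|u_t-u_0|\le C't$. Their limit is a geodesic ray $\{u_t\}_t$ from $u_0$ with $|u_t-r_t+tS|\le C$.

The function $I_\theta(u_t)$ is affine and bounded, hence constant. As $\eta_\psi\ge0$, the function $\cD(u_t)$ is convex (\cite{BP08}; see the proof of \cite[Proposition 5.5]{DZ24}). Its slope at infinity is nonpositive and it has a minimum at $0$, so it is constant too. Thus each $u_t$ minimizes $\cD$, and $\int e^{-u_t}d\mu=\int e^{-u_0}d\mu$. By \cite[Proposition 5.2]{DZ24}, each $u_t$ solves \eqref{eq:KE}.

\emph{Step 2: the vector field.} By \eqref{eq:Nadel}, the embedding by a very ample line bundle realizes $\Aut^0(X)$ as a closed subgroup of some $\mathrm{PGL}(N+1,\mathbb C)$. The stabilizer $K$ of $\nu_{u_0}$ in $\Aut^0(X)$ is compact, by Furstenberg's argument. Indeed, $\nu_{u_0}$ charges no hyperplane. If $g_j\to\infty$, then suitably normalized matrices subconverge to a singular one, and $(g_j)_*\nu_{u_0}$ subconverges to a measure on a hyperplane.

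Apply Theorem \ref{thm:BM} on $[0,k]$ to get $\xi_k$. Since $\nu_{u_t}=\theta_{u_t}^n/\vol\{\theta\}$, we have $\xi_k\in\operatorname{Lie}K$ and $\nu_{u_t}=\exp(t\,i\xi_k)_*\nu_{u_0}$. Differentiating at $t=0$ in the sense of distributions gives $i(\xi_k-\xi_1)\in\operatorname{Lie}K$. A compact subgroup of $\mathrm{PGL}(N+1,\mathbb C)$ has no complex line in its Lie algebra. So $\xi_k=\xi_1=:\xi$ for all $k$. The field $\xi$ has a zero by Borel's fixed point theorem, so it is a product field unless $\xi=0$. With $g_t=\exp(t\,i\xi)$, \eqref{eq:action} gives $(u_t)^{g_t}=u_0$ for all $t\ge0$.

\emph{Step 3: identification of $v$.} Let $u\in\PSH(X,\theta)$. By \eqref{eq:char}, $v(u)\ge\tau$ if and only if $u\le u_t+t(S-\tau)+O(1)$ uniformly in $t>0$. Apply $g_t$, and recall that $u_0=V_\theta+O(1)$. The condition becomes $\sup_Xu^{g_t}\le t(S-\tau)+O(1)$. Therefore
\[
v(u)=S-\limsup_{t\to\infty}\frac1t\sup_Xu^{g_t}.
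\]
If $\xi=0$, this gives $v(V_\theta)=S$, contradicting Lemma \ref{lem:S}. So $\xi$ is a product field.

The supremum of a $\theta$-psh function and its mean over a fixed polydisc $B$ differ by a uniformly bounded amount. So we may replace $\sup_X$ above by the mean over $B$. Apply the formula to a strictly $\theta$-psh $u$ and to $u+\varepsilon\log|\fa|^2$. By \eqref{eq:wt} we get $v(\fa)=v_\xi(\fa)$.
\end{proof}

\section{Connections with birational geometry}\label{sec:bir}

In \S\ref{sec:qm} and \S\ref{sec:div} we assume that $\eta_\psi\ge0$ and $\delta_\psi\ge1$. We fix $v\in\Val_X$ with $A_\psi(v)=S_\theta(v)$.

\subsection{Quasi-monomial valuations}\label{sec:qm}

\begin{proposition}\label{prop:qm}
The valuation $v$ is quasi-monomial.
\end{proposition}

\begin{proof}
The valuation ideals $\fa_m=\{v\ge m\}$ form a graded sequence whose log canonical threshold is at most $A_X(v)$. By \cite[Theorem 1.1]{Xu20}, this threshold is computed by a quasi-monomial valuation $w$. Normalize $\inf_mw(\fa_m)/m=1$. Then $A_X(w)\le A_X(v)$. Since $\fa^k\subset\fa_{\lfloor kv(\fa)\rfloor}$, we have $w\ge v$ on all ideals, hence on all qpsh functions. By Corollary \ref{cor:Phi},
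\[
A_\psi(w)\le A_\psi(v)=v(\Phi_v)\le w(\Phi_v)\le S_\theta(w)\le A_\psi(w).
\]
So $w(\Phi_v)=S_\theta(w)$, and $w$ is a multiple of $v$.
\end{proof}

\subsection{Twists with analytic singularities}\label{sec:div}

\begin{proposition}\label{prop:div}
If $\psi$ has analytic singularities, there is a divisorial valuation $w$ with $A_\psi(w)=S_\theta(w)$ and $Z(w)=Z(v)$.
\end{proposition}

We first recall the algebraic input. A \emph{complement} on $X$ is an effective $\QQ$-divisor $\Gamma\sim_\QQ-K_X$ with $(X,\Gamma)$ log canonical. We write $A_{X,D}(w)=A_X(w)-w(D)$. A pair $(X,D)$ is log Fano if it is klt and $-(K_X+D)$ is ample.

\begin{theorem}[\cite{LXZ22,XZ25,Che25}]\label{thm:fg}
Let $(X,\Delta)$ be log Fano, and let $\pi:Y\to X$ be a log resolution. Let $E$ be a reduced divisor such that $E+\mathrm{Exc}(\pi)+\pi_*^{-1}\Delta$ has simple normal crossing support, and let $v$ be monomial with respect to $(Y,E)$. Suppose that $\Gamma\ge\Delta$ is a complement with $A_{X,\Gamma}(v)=0$, and that $\pi_*^{-1}(\Gamma-\Delta)$ dominates an effective ample $\QQ$-divisor containing no stratum of $E$. Then $\mathrm{gr}_v\bigoplus_{m\in\mathbb N^s}H^0(X,\sum m_kL_k)$ is finitely generated for any line bundles $L_1,\dots,L_s$.
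\end{theorem}

The hypothesis says that $v$ is a monomial lc place of a special complement. Such a valuation lies on a model of dlt Fano type (see \cite{XZ25} and \cite[\S1.1]{Che25}), where \cite[Theorem 1.1]{Che25} applies.

Let $L$ be a big $\QQ$-divisor and $m$ sufficiently divisible. A basis $s_1,\dots,s_N$ of $H^0(X,mL)$ gives a basis type divisor $\frac1{mN}\sum\operatorname{div}s_k$. Let $S_{L,m}(w)$ be the maximum of $w$ over these divisors. It is attained by every basis compatible with the filtration defined by $w$. By \cite[\S3]{BJ20}, $S_{L,m}(w)\to S_L(w)$, and for each $\kappa>0$ and large $m$ we have $S_{L,m}(w)\le(1+\kappa)S_L(w)$ for all $w\in\Val_X$.

On divisorial valuations this $S_L$ agrees with the one in \S\ref{sec:S}. The two then agree on quasi-monomial valuations: both are monotone and homogeneous, hence continuous on open monomial cones.

By \eqref{eq:Nadel}, $\{\theta\}$ is the class of an $\RR$-divisor. If $\{\theta\}-L$ and $L-(1-\kappa)\{\theta\}$ are pseudoeffective, then
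\begin{equation}\label{eq:compare}
(1-\kappa)^{n+1}S_\theta\le S_L\le(1-\kappa)^{-n}S_\theta .
\end{equation}
Indeed, $\vol(L)S_L(w)$ does not decrease when a pseudoeffective class is added to $L$, because adding a positive current decreases neither $w(u)$ nor the Monge--Amp\`ere mass.

\begin{proof}[Proof of Proposition \ref{prop:div}]
By Proposition \ref{prop:qm}, $v$ lies in an open cone $\mathcal C\simeq\RR^r_{>0}$ of monomial valuations on some model. We may assume that its weights are linearly independent over $\QQ$ \cite[\S3]{JM12}, and that $r\ge2$. All valuations in $\mathcal C$ have the same center, and $A_X$ is linear on $\mathcal C$. For an ideal $\fa$, the function $w\mapsto w(\fa)$ on $\mathcal C$ is a minimum of finitely many integral linear forms. So it is concave, and linear near $v$.

\emph{Step 1. For each effective divisor $G$ there is a rational $\varepsilon>0$ such that there are log Fano pairs $(X,D)$ with $D\ge\varepsilon G$ and $A_{X,D}(v)$ arbitrarily small.}

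By openness and (V4), there is $\gamma>0$ with $w(V_\theta)\le(1-\gamma)A_\psi(w)$ for all $w$. Fix a rational $c\in(\frac12,1)$. Choose a $\QQ$-divisor $L$ close to $\{\theta\}$, with $\{\theta\}-L$ ample. Any two filtrations of a finite-dimensional space have a common compatible basis. So for large $m$ there is a basis type divisor $D_m$ compatible both with $v$ and with the subspaces $H^0(X,mL-kG)$. By \eqref{eq:compare}, we can choose $L$ and then $m$ so that
\[
w(D_m)\le\big(1+\gamma(1-c)\big)S_\theta(w)\ \text{ for all divisorial }w,\qquad v(D_m)\ge cS_\theta(v).
\]
The divisor $D_m$ contains $G$ with multiplicity at least $\sum_{k\ge1}h^0(mL-kG)/(m\,h^0(mL))$. For large $m$, and $L$ near $\{\theta\}$, this exceeds a number $2\varepsilon>0$ depending only on $G$ and $\{\theta\}$.

The function $\varphi=(1-c)V_\theta+\psi$ is a potential of a positive current in the class $M=(1-c)\{\theta\}+\{\eta\}$. For all divisorial $w$,
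\begin{equation}\label{eq:klt}
c\,w(D_m)+w(\varphi)\le\big(1-\gamma(1-c)^2\big)A_\psi(w)+w(\psi)<A_X(w).
\end{equation}
The class $-K_X-cL-M=c(\{\theta\}-L)$ is ample. Choose a $\QQ$-divisor $M'$ with both $M'-M$ and $-K_X-cL-M'$ ample. For $k$ large and divisible, $\mathcal O_X(kM')\otimes\cI(k\varphi)$ is globally generated, by Nadel vanishing and Castelnuovo--Mumford regularity. Let $s$ be a general section, and put $D=cD_m+\frac1k\operatorname{div}s$. By \eqref{eq:Dem}, \eqref{eq:klt} and Bertini's theorem, $(X,D)$ is klt, hence log Fano. We have $D\ge\varepsilon G$, and \eqref{eq:Dem} gives
\[
A_{X,D}(v)\le A_\psi(v)-c^2S_\theta(v)+A_X(v)/k=(1-c^2)S_\theta(v)+A_X(v)/k.
\]
This is small for $c$ near $1$ and $k$ large.

\emph{Step 2. There is a complement $\Gamma\ge\varepsilon G$ with $A_{X,\Gamma}(v)=0$.}

We argue as in \cite{BLX22,LXZ22}. Consider $\QQ$-factorial pairs $(X',B)$ of dimension $n$, with $X'$ of Fano type and $B$ dominated by a complement. Assume that each coefficient of $B$ is a coefficient of $\varepsilon G$ or has the form $1-1/k$. By \cite[Theorem 1.7]{Bir19}, applied after a $-(K_{X'}+B)$-MMP, there is $N=N(n,\varepsilon G)$ such that every such $B$ is dominated by a complement $B^+$ with $NB^+$ integral.

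For a log canonical pair $(X,D)$, the function $A_{X,D}$ on $\mathcal C$ is convex and homogeneous, and lies between $0$ and $A_X$. So it is Lipschitz on a fixed neighborhood of $v$, with a constant $C$ independent of $D$. Let $\kappa>0$ be small, with $(C+1)\kappa<1/(N+1)$. By Diophantine approximation \cite[Lemma 2.7]{LX18}, $v$ is a positive combination of finitely many $v_k\in\mathcal C$ such that $q_kv_k$ has integral weights and $|v_k-v|<\kappa/q_k$, for some positive integers $q_k$. Then $q_kv_k$ is a positive integer multiple of $\ord_{E_k}$, for an exceptional divisor $E_k$. Take $D$ from Step 1 with $A_{X,D}(v)<\kappa/\max q_k$. We get
\[
A_{X,D}(E_k)\le q_kA_{X,D}(v_k)\le(C+1)\kappa<1/(N+1).
\]
By \cite[Corollary 1.4.3]{BCHM10}, there is a $\QQ$-factorial model $p:X'\to X$ extracting exactly the $E_k$. Write $K_{X'}+D'=p^*(K_X+D)$. The pair $(X',D')$ is klt with $-(K_{X'}+D')$ nef and big, and
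\[
D'\ge B:=\varepsilon\,p_*^{-1}G+\tfrac N{N+1}\textstyle\sum E_k,
\]
where the sum is over the distinct $E_k$. So $B^+$ exists. Each $E_k$ has coefficient $1$ in $B^+$, because $NB^+$ is integral. Then $\Gamma=p_*B^+\geq\varepsilon G$ is a complement with $A_{X,\Gamma}(v_k)=0$ for all $k$. By convexity $A_{X,\Gamma}(v)=0$.

\emph{Step 3. The valuation $v$ satisfies the hypothesis of Theorem \ref{thm:fg}.}

Let $H$ be an effective ample divisor. Step 2 gives a complement $\Gamma_1\ge2\varepsilon_1H$ with $A_{X,\Gamma_1}(v)=0$. For small rational $a>0$, put $\Delta=(1-a)\Gamma_1-\varepsilon_1H$. It is effective and klt, and $-(K_X+\Delta)\sim_\QQ\varepsilon_1H-aK_X$ is ample. Choose $\pi:(Y,E)\to(X,\Delta)$ as in Theorem \ref{thm:fg}, and a general very ample divisor $G_Y$ on $Y$. Step 2 gives a complement $\Gamma_2\ge\varepsilon_2\pi_*G_Y$ with $A_{X,\Gamma_2}(v)=0$. Then $\Gamma=(1-a)\Gamma_1+a\Gamma_2$ has the required properties.

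\emph{Step 4. Conclusion.}

Choose line bundles $L_1,\dots,L_s$ whose cone contains a neighborhood of $\{\theta\}$. By Theorem \ref{thm:fg}, the associated graded ring of their multi-section ring is generated by the classes of finitely many homogeneous sections $s_k$. Let $U\subset\mathcal C$ be a ball centered at $v$ on which all the functions $w\mapsto w(s_k)$ are linear. Since $\psi$ has analytic singularities, we may assume that $A_\psi$ is linear on $U$ too.

Let $w\in U$ have rational weights, and let $w'\in U$ be its reflection in $v$. For a $\QQ$-divisor $L$ near $\{\theta\}$ and $m$ divisible, $H^0(X,mL)$ has a basis compatible with $v$ that consists of monomials in the $s_k$. Its basis type divisor $D_m$ satisfies
\[
S_{L,m}(w)+S_{L,m}(w')\ge w(D_m)+w'(D_m)=2v(D_m)=2S_{L,m}(v).
\]
Let $m\to\infty$, and then $L\to\{\theta\}$ using \eqref{eq:compare}. We obtain
\[
S_\theta(w)+S_\theta(w')\ge2S_\theta(v)=2A_\psi(v)=A_\psi(w)+A_\psi(w').
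\]
As $A_\psi\ge S_\theta$, this forces $A_\psi(w)=S_\theta(w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:exist} and Proposition \ref{prop:converse} give (i)$\Leftrightarrow$(ii). Clearly (ii)$\Rightarrow$(iii)$\Rightarrow$(iv), and (iv) implies $\delta_\psi\ge1$. So (iii)$\Rightarrow$(ii) follows from Corollary \ref{cor:Phi} and Proposition \ref{prop:qm}. If (iv) holds and $\psi$ has analytic singularities, then Proposition \ref{prop:div} verifies the hypothesis of Proposition \ref{prop:exist}, and (i) follows.
\end{proof}

\subsection{Divisors do not suffice in general}

\begin{proposition}\label{prop:example}
On $X=\mathbb P^2$ there are a K\"ahler form $\theta$ and a klt twist $\eta_\psi\ge0$ such that $A_\psi(E)>S_\theta(E)$ for every prime divisor $E$ over $X$, while \eqref{eq:KE} has no solution.
\end{proposition}

\begin{proof}
Let $\omega\in c_1(\mathcal O(1))$ be the Fubini--Study form. Since $3\omega$ is KE, $A_X\ge3S_\omega$ on $\Val_X$. Let $v$ be the monomial valuation with weights $(1,\sqrt2)$ in affine coordinates. The standard simplex has barycenter $(\frac13,\frac13)$, so $3S_\omega(v)=1+\sqrt2=A_X(v)$.

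Let $\psi\in\PSH(X,\omega)$ be the potential $\Phi_v$ of Corollary \ref{cor:Phi} for the form $\omega$. Take $\eta=\omega$ and $\theta=2\omega$. We have $w(\psi)\le S_\omega(w)<A_X(w)$ for all $w$, so $e^{-\psi}\in L^1$ by Lemma \ref{lem:val}. Moreover
\[
A_\psi(w)-S_\theta(w)=\big(A_X(w)-3S_\omega(w)\big)+\big(S_\omega(w)-w(\psi)\big)\ge0,
\]
with equality exactly for the multiples of $v$. None of these is divisorial.

By Lemma \ref{lem:S}, the non-pluripolar measure $\eta_\psi^2$ is nonzero. If there were a product field $\xi$, this measure would be invariant under the flow of $i\xi$. That flow takes all points outside a pluripolar set to $F_\xi$, so the measure would be carried by $F_\xi$, which is impossible. Hence $v$ is not a product valuation, and there is no solution by Proposition \ref{prop:converse}.
\end{proof}

\end{document}
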